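\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{quest}[theorem]{Question}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[One and a half generation with expansion]
{One and a half generation \\ with expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which elements of a finite simple group $G$ belong to a
generating pair whose Cayley graph is an expander. They are the
elements whose conjugacy class has size at least a fixed power of
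$|G|$. We also prove that, when $G$ is large, any bounded number of
such elements have a common expanding partner.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the theorem of Guralnick and Kantor \cite{GK},
which answered a question of Steinberg \cite{St}: for every element
$x\ne1$ of a finite simple group $G$ there is $y$ with
$G=\langle x,y\rangle$. We ask for which $x$ the partner $y$ can be
chosen so that the Cayley graph is an expander.

Simple groups will always be nonabelian. A subset $S$ of a finite
group $G$ is \emph{$\eps$-expanding} if, in every unitary
representation without nonzero invariant vectors, every unit vector is
moved a distance at least $\eps$ by some element of $S$. For sets of
bounded size this is equivalent, up to changing $\eps$, to expansion
of the Cayley graph. Our main result is the following.

\begin{theorem}\label{th:main}
Let $G$ be a finite simple group and let $x\in G$.
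\begin{enumerate}
\item[(i)] If $|x^G|\ge|G|^\delta$ with $\delta>0$, then there is
$y\in G$ such that $\{x,y\}$ is $\eps$-expanding, where $\eps>0$
depends only on $\delta$.
\item[(ii)] If $\{x,y\}$ is $\eps$-expanding for some $y\in G$, then
$|x^G|\ge|G|^\delta$, where $\delta>0$ depends only on $\eps$.
\end{enumerate}
\end{theorem}

Part (i) holds for several elements at once.

\begin{theorem}\label{th:many}
For every $\delta>0$ and $k\ge1$ there are $\eps>0$ and $N$ with the
following property. If $G$ is a finite simple group of order at least
$N$, and $x_1,\dots,x_k\in G$ satisfy $|x_i^G|\ge|G|^\delta$, then
there is $y\in G$ such that all the pairs $\{x_i,y\}$ are
$\eps$-expanding. For $k\le2$ no condition on $|G|$ is needed.
\end{theorem}

For $k=3$ neither hypothesis can be dropped, even if one asks only for
generation. The groups $A_5$ and $\Sp_{2m}(2)$, $m\ge3$, contain three
nontrivial elements with no common partner \cite{BGK}.

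Every finite simple group has an expanding set of bounded size, by the
work of Kassabov, Lubotzky and Nikolov \cite{Ka,KLN}, completed in
\cite{Suz}. Breuillard, Green, Guralnick and Tao \cite{BGGT} proved
that random pairs expand in groups of Lie type of bounded rank, and
raised the problem of finding expanding pairs in $A_n$. Caprace and
Kassabov \cite{CK} found such pairs for $n=p^7-1$. In these results
the generators are constructed or are random. Prescribing one of them
is a common refinement of the problems of \cite{St} and \cite{BGGT};
we have not seen it posed in print in this form.

In bounded rank, Becker and Breuillard \cite{BB} have recently shown
that very few conjugacy classes of generating pairs fail to expand.
The bounded rank case of our theorems can be deduced from their result
and \cite{FGG}. We give a direct proof of that case, but what is new
here is the case of alternating groups and classical groups of
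unbounded rank. There uniform expansion for all bounded generating
sets is false \cite{LW,So}, and we know of no earlier positive result
for an arbitrary prescribed element with a large class. The proof of
part (ii) adapts the examples of \cite{LW}.

The method comes from the paper of Guralnick, Kunyavski\u\i, Plotkin
and Shalev \cite{GKPS} on the solvable radical. In Lemma 3.4 of that
paper one generator permutes a family of simple factors, and the other
carries several pieces of data. Powers and commutators then isolate
one factor, and the permutation spreads it over the whole group. We
carry this out with words of bounded length, using blocks of points or
subspaces in place of the factors. In bounded rank we use the other
argument of \cite{GKPS}: one and a half generation shows that a
Zariski closed condition on the partner is proper, so that many such
conditions can be avoided together. The proofs depend on the
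classification of finite simple groups.

\section{Expanding sets}\label{sec:exp}

\begin{defn}
Let $S$ and $Y$ be subsets of a finite group $G$. We say that $S$
\emph{controls} $Y$ with constant $C$ if
$$\max_{g\in Y}\|gv-v\|\le C\max_{s\in S}\|sv-v\|$$
for every vector $v$ in every unitary representation of $G$.
\end{defn}

We omit the constant when it is bounded in terms of the parameters
under discussion. The following standard facts (cf.\ \cite{KLN}) will
be used without comment.
\begin{enumerate}
\item[(a)] Words of bounded length in controlled elements, and
products of boundedly many controlled sets, are controlled. This is
the triangle inequality.
\item[(b)] An $\eps$-expanding subset of a subgroup $H$ controls $H$
with constant $2/\eps$. To see this, project $v$ away from the
$H$-invariant vectors.
\item[(c)] If $S$ controls $G$ with constant $C$, then $S$ is
$C^{-1}$-expanding, and so is its image in any quotient. To see this,
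average $gv$ over $G$.
\end{enumerate}

We need two theorems on simple groups.

\begin{theorem}[\cite{KLN,Suz}]\label{th:KLN}
There are absolute constants $K$ and $\eps_0>0$ such that every finite
simple group has an $\eps_0$-expanding set of at most $K$ elements.
\end{theorem}

\begin{theorem}[\cite{LiS}]\label{th:LS}
There is an absolute constant $c$ such that, for every nontrivial
conjugacy class $\mathcal C$ of a finite simple group $H$, we have
$\mathcal C^L=H$ whenever $L\ge c\log|H|/\log|\mathcal C|$.
\end{theorem}

\begin{lemma}\label{lem:conj}
Let $H$ be a finite quasisimple group, and let $z\in H$. Suppose that
the class of the image of $z$ in $\bar H=H/Z(H)$ has size at least
$|\bar H|^\gamma$, where $\gamma>0$. Then $H$ is controlled by $l$
conjugates of $z$, where $l$ and the constant depend only on $\gamma$.
\end{lemma}

\begin{proof}
By Theorems \ref{th:KLN} and \ref{th:LS} there is a set $S\subseteq H$
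of at most $K$ bounded products of conjugates of $z$ whose image in
$\bar H$ is $\eps_0$-expanding. Let $v$ be a unit vector in a
nontrivial irreducible representation $U$ of $H$. Then $U\otimes\bar U$
is a representation of $\bar H$. The component of $v\otimes\bar v$
orthogonal to the invariants has squared norm $1-1/\dim U\ge1/2$. So
some $s\in S$ moves $v\otimes\bar v$ by at least $\eps_0/\sqrt2$, and
hence moves $v$ by at least $\eps_0/\sqrt8$. The resulting inequality
$\sum_{s\in S}\|sv-v\|^2\ge\eps_0^2\|v\|^2/8$ passes to direct sums.
Thus $S$ is $\eps_0/\sqrt{8K}$-expanding in $H$.
\end{proof}

\section{Alternating groups}\label{sec:alt}

We begin with permutations, where the main idea is easiest to see. In
this section and the next, groups act on the right, and ``bounded''
means bounded in terms of $\delta$ and $k$.

\begin{prop}\label{pr:alt}
Let $n$ be large in terms of $\delta$ and $k$, and let
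$x_1,\dots,x_k\in A_n$ each move at least $\delta n$ points. Then
there is $y\in A_n$ such that each pair $\{x_i,y\}$ controls $A_n$.
\end{prop}

\begin{lemma}\label{lem:glue}
Let $\Omega_1,\Omega_2$ be finite sets and put
$J=\Omega_2\setminus\Omega_1$. If $|J|\le|\Omega_1\cap\Omega_2|$ and
$|\Omega_1|,|\Omega_2|\ge|J|+2$, then
$$\Alt(\Omega_1\cup\Omega_2)=\Alt(\Omega_1)\Alt(\Omega_2)\Alt(\Omega_1).$$
\end{lemma}

\begin{proof}
Both groups $\Alt(\Omega_j)$ are $|J|$-transitive. Given $g$, choose
$h_1\in\Alt(\Omega_1)$ with $Jgh_1\subseteq\Omega_2$. Then choose
$h_2\in\Alt(\Omega_2)$ such that $gh_1h_2$ fixes $J$ pointwise.
\end{proof}

The next lemma stores a whole expanding set in one permutation. The
spacing of the coordinates is a classical device \cite{NN}.

\begin{lemma}\label{lem:code}
There are absolute constants $\nu$ and $e$, with $\nu$ even, having
the following property. Let $r\ge3e$ be odd and let $b\ge4$ be even.
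Let $C$ be a disjoint union of blocks $C_t$, $t\in\Z/r$, of size $b$,
and let $\sigma$ be a permutation of order $r$ with
$C_t\sigma=C_{t+1}$. Then there is a product $c$ of $\nu b/2$ disjoint
$3$-cycles, supported in $C_0\cup\dots\cup C_{e-1}$, such that
$\{\sigma,c\}$ controls $\Alt(C)$ with a constant depending only
on $r$.
\end{lemma}

\begin{proof}
Put $W=C_0\cup C_1$. A double transposition in $A_4$ is a commutator
of two $3$-cycles. So a fixed point free involution of $W$ is a
commutator of two elements, each a product of $b/2$ disjoint
$3$-cycles. Apply Lemma \ref{lem:conj} to this involution. We obtain
elements $g_1,\dots,g_\nu$ of that cycle type, with $\nu$ an absolute
constant, such that the commutators $[g_{2j-1},g_{2j}]$ control
$\Alt(W)$.

Put $e_j=2\cdot3^j$, $e=e_\nu+2$ and $c=\prod_jg_j^{\sigma^{e_j}}$.
The differences $e_i-e_j$ with $i\ne j$ are distinct and even, and
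$r\ge3e$. Hence for $i\ne j$ the supports of $c^{\sigma^{-e_i}}$ and
$c^{\sigma^{-e_j}}$ meet only inside $W$. These two elements act on
$W$ as $g_i$ and $g_j$, so their commutator is $[g_i,g_j]$. Thus
$\Alt(W)$ is controlled, and so is each $\Alt(C_t\cup C_{t+1})$.
Finish by applying Lemma \ref{lem:glue} at most $r$ times.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:alt}]
Fix distinct primes $p_0,\dots,p_k\ge5k$, and put
$$M=\nu(p_1+\dots+p_k)/2,\qquad d=e+M.$$
Fix an odd $r\ge3kd$, large in terms of $\delta$ and $k$, such that
$r$ is prime to all the $p_i$ and $r+M$ is prime to $p_0$. Let $b$ be
the largest even integer such that $n=(r+M)b+p_0m_0$ for some integer
$m_0\ge0$. Then $m_0$ is bounded. Put $m_i=\nu b/2$ for $i\ge1$.

We shall take $y=\sigma z_0z_1\cdots z_k$, with factors of disjoint
supports. The factor $z_i$ will be a product of $m_i$ cycles of length
$p_i$. It will cyclically permute $p_i$ sets of size $m_i$, called its
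\emph{layers}, each of which meets each of its cycles once. Let $A$ be
the union of all the layers. Then $|A|=Mb+p_0m_0$, and the complement
$C$ of $A$ has size $rb$. The factor $\sigma$ will act on $C$ as in
Lemma \ref{lem:code}. The orders of the factors are odd, bounded and
pairwise coprime. So $y\in A_n$, and every factor is a bounded power
of $y$.

We first choose the layers. For each $j$ there is a set $\Omega_j$ of
at least $2^{-k}\delta n$ points moved by $x_j$, all of which are moved
by exactly the same members of $\{x_1,\dots,x_k\}$. For all $i$ and $j$
we take five layers of $z_i$ from $\Omega_j$, and we take the remaining
layers from $\Omega_1$. The points are picked one at a time, avoiding
the images of earlier points under $1$, $x_j^{\pm1}$ and
$x_jx_{j'}^{-1}$. This forbids at most $(k+1)^2|A|$ points, so it is
possible when $r$ is large. We may also assume $|A|\le n/4$. As a
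result:
\begin{enumerate}
\item each $x_j$ either fixes a given layer pointwise or maps it into
$C$, and it maps at least five layers of each $z_i$ into $C$;
\item distinct points of $A$ have distinct images under any two of the
elements $x_j$.
\end{enumerate}

We now choose $\sigma$. For $i\ge1$ put $z_i'=z_i^{x_i}$. At least five
layers of $z_i'$, say $L_1,\dots,L_5$, lie in $C$. By (2) the elements
$z_i'$ have disjoint supports. Let $c_i$ be the product of $3$-cycles
which, inside each cycle of $z_i'$, permutes the three points lying in
$L_1,L_2,L_3$.

Reserve $2d$ consecutive blocks of $C$ for each $i$. We are free to
decide which points go into which positions of which blocks. Place
$L_1\cup L_2\cup L_3$ in the first $e$ reserved blocks, in such a way
that $c_i$ is a conjugate of the element $c$ of Lemma \ref{lem:code}
by a power of $\sigma$. Place the other layers of $z_i'$ that lie in
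$C$, except $L_5$, in the next $M$ blocks. Finally place $L_5$ so that
$\sigma^d$ takes each point of $L_4$ to the point of $L_5$ in the same
cycle of $z_i'$. Fill the remaining positions arbitrarily. This
defines $y$.

Fix $i\ge1$. Each cycle of $z_i'$ meets exactly one cycle of
$(z_i')^{\sigma^d}$, namely its own translate. The two cycles share
their points in $A$ and one point of $L_5$, so together they cover at
least $p_i+4$ points. A transitive group generated by cycles of prime
length is primitive. By Jordan's theorem, the two cycles therefore
generate the alternating group on the union of their supports. The
configuration is the same for every cycle of $z_i'$. Hence
$\langle z_i',(z_i')^{\sigma^d}\rangle$ is a diagonal copy of an
alternating group of bounded degree, and it contains $c_i$. So $c_i$
is a word of bounded length in $x_i$ and $y$. By Lemma \ref{lem:code},
the pair $\{x_i,y\}$ controls $\Alt(C)$, the pointwise stabilizer
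of $A$.

Conjugating by $x_i$ and applying Lemma \ref{lem:glue}, we control the
pointwise stabilizer of $B=A\cap Ax_i$. By (1), the set $B$ omits a
layer of every $z_j$. So boundedly many of the translates $By^t$ have
empty intersection. A bounded number of further applications of Lemma
\ref{lem:glue} shows that $A_n$ is controlled.
\end{proof}

\section{Classical groups}\label{sec:cl}

Let $G$ be one of the groups $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$,
$\Omega_n^\epsilon(q)$, where in the last case $q$ is odd if $n$ is
odd. Put $F=\F_{q^2}$ in the unitary case and $F=\F_q$ otherwise. The
\emph{support} of $x\in G$ is the minimum, over $\mu\in F$, of the
rank of $x-\mu$ on the natural module.

\begin{prop}\label{pr:cl}
Let $n$ be large in terms of $\delta$ and $k$, and let
$x_1,\dots,x_k\in G$ have support at least $\delta n$. Then there is
$y\in G$ such that each pair $\{x_i,y\}$ controls $G$.
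\end{prop}

Except in the linear case, let $V$ be the natural module with its form
$\beta$, and also with its quadratic form in the orthogonal case. In
the linear case let $V$ be the direct sum of the natural module and
its dual, with the alternating form $\beta$ given by the pairing. In
that case we agree that all subspaces and maps respect the
decomposition, and that all vectors lie in one of the two summands.
Put $m=\dim V$.

A \emph{formed space} is a space with a structure of the same kind as
$V$, possibly degenerate. Isometries are injective. The \emph{norm} of
a vector $v$ is the value of the quadratic form in the orthogonal
case, and $\beta(v,v)$ otherwise. We write $G_S$ for the pointwise
stabilizer of a subspace $S$. If $W$ is nondegenerate, then
$G(W)=G_{W^\perp}$ is the corresponding classical group on $W$.

If $2\dim S+4\le m$, then $S^\perp$ contains a hyperbolic plane. By
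Witt's theorem, every isometry $S\to V$ is then induced by an element
of $G$, since the determinant, spinor norm or Dickson invariant can be
corrected on that plane.

\begin{lemma}\label{lem:gen}
Let $S_0\le S\le V$, and let $S_0\oplus M$ be a formed space extending
$S_0$. Let $x_1,\dots,x_k\in G$ have support at least $s$. If $k=0$,
put $s=m$. Suppose that
$$2\bigl(\dim S+(k+1)\dim M\bigr)+k+4\le s.$$
Then the inclusion of $S_0$ extends to an isometry $S_0\oplus M\to V$
such that the image $M'$ of $M$ meets $S$ trivially and each sum
$S+M'+M'x_i$ is direct.
\end{lemma}

\begin{proof}
We choose the images of a basis of $M$ one at a time. After choosing
$v$, we add $v$ to $S_0$ and add $v,vx_1,\dots,vx_k$ to $S$. So it is
enough to find one vector $v$ with a prescribed norm and prescribed
inner products with $S$, such that $v\notin S$ and
$v(x_i-\mu)\notin S$ for all $i$ and all $\mu\in F$. Here we may
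assume that $2\dim S+k+4\le s$.

A hyperbolic plane in $S^\perp$ represents every possible norm. Hence
the vectors with the prescribed norm and inner products form a
proportion at least $|F|^{-\dim S-2}$ of $V$ (of the relevant summand,
in the linear case). For $k\ge1$ the excluded vectors form a
proportion at most $(k|F|+1)|F|^{\dim S-s}$, which is smaller. The
same bound holds for $k=0$, except in the linear case. There the
prescribed vectors and the excluded vectors are governed by the two
different summands of $S$, and it suffices that $\dim S<n$.
\end{proof}

The following lemma replaces Lemma \ref{lem:glue}.

\begin{lemma}\label{lem:fix}
Let $m\ge10$, and let $S,S'\le V$ have dimension at most $m/10$. Then
$G_{S\cap S'}=G_SG_{S'}G_SG_{S'}G_S$.
\end{lemma}

\begin{proof}
Write $S=(S\cap S')\oplus E$, and let $g\in G_{S\cap S'}$. By Lemma
\ref{lem:gen} with $k=0$ and Witt's theorem, some $h\in G_S$ satisfies
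$(S+Eg)h\cap(S+S')=S$. Then $Egh\cap S'\le S\cap S'$, which forces
$Egh\cap S'=0$. Replacing $g$ by $gh$, we may assume that
$Eg\cap S'=0$.

By Lemma \ref{lem:gen} there are isometries $\iota_1,\iota_2:E\to V$,
with images meeting $S+S'$ trivially, such that
\begin{align*}
\beta(v\iota_1,w)&=\beta(v\iota_2,w)=\beta(v,w)&&(w\in S),\\
\beta(v\iota_1,w)&=\beta(v,w),\quad
\beta(v\iota_2,w)=\beta(vg,w)&&(w\in S').
\end{align*}
These prescriptions agree on $S\cap S'$, because $g$ fixes that
subspace pointwise. Witt's theorem gives $h_1,h_3\in G_{S'}$ and
$h_2\in G_S$ with
$$vh_1=v\iota_1,\qquad v\iota_1h_2=v\iota_2,\qquad v\iota_2h_3=vg
\qquad(v\in E).$$
Hence $g\in G_Sh_1h_2h_3$.
\end{proof}

In Section \ref{sec:alt} we moved a set of points completely off
itself. The analogue for subspaces fails. For instance, if $x+x^{-1}$
is a nonzero scalar, then no nonzero nondegenerate subspace $Z$ is
orthogonal to $Zx$. The next lemma, the main step of the proof, gets
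around this. It steers $Z$ back to itself along a prescribed route.
Following subspaces along a word, and defining a generator only when
it is needed, is related to the trajectory method of \cite{EJ}.

\begin{lemma}\label{lem:route}
Given $k,l\ge1$, there are a prime $p>3$ and a constant $C$ with the
following property. Let $Z\le V$ be nondegenerate of dimension
$d\ge1$, and let $f_1,\dots,f_l\in G(Z)$. Let $x_1,\dots,x_k\in G$
have support at least $Cd$ and satisfy $Z\cap Zx_i=0$. Then there are
a nondegenerate subspace $T\le Z^\perp$ with $\dim T\le Cd$ and an
element $u\in G(T)$ of order $p$ such that, for each $i$:
\begin{enumerate}
\item[(i)] each $f_j$ agrees on $Z$ with a word of length at most $C$
in $x_i$ and $u$;
\item[(ii)] $\bigcap_{t\in\Z/p}(T\cap Tx_i^{-1})u^t=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
All the spaces below have dimension $O_{k,l}(d)$, so Lemma
\ref{lem:gen} applies to them when $C$ is large. Put $f_0=1$ and write
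$$Z+\sum_iZx_i^{-1}=Z\perp P.$$
For $v\in Z$ write $vx_i^{-1}=\lambda_i(v)+\pi_i(v)$, with
$\lambda_i(v)\in Z$ and $\pi_i(v)\in P$. The map $\pi_i$ is injective,
because $Z\cap Zx_i=0$.

\emph{Step 1: the routes.} For each pair $(i,j)$ in turn, with
$1\le i\le k$ and $0\le j\le l$, we define subspaces $P_{ij}$ and
$Y_{ij}$ of $Z^\perp$. Let $S$ be the sum of $Z$, $P$, $Zx_i$ and the
subspaces defined for earlier pairs. Since $\pi_i$ is injective, Lemma
\ref{lem:gen} gives an isometry $\varphi_{ij}:P\to Z^\perp$ such that
\begin{equation}\label{eq:orth}
\beta\bigl(\varphi_{ij}\pi_i(v),\pi_i(v')\bigr)
=-\beta\bigl(\lambda_i(v),\lambda_i(v')\bigr)\qquad(v,v'\in Z),
\end{equation}
and whose image $P_{ij}$ makes the sum $S+P_{ij}+P_{ij}x_i$ direct.
Define
$$\psi_{ij}(v)=\bigl(\lambda_i(vf_j)+\varphi_{ij}\pi_i(vf_j)\bigr)x_i
\qquad(v\in Z).$$
This is an isometry of $Z$ onto a subspace $Y_{ij}$. By
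\eqref{eq:orth}, the vector $\psi_{ij}(v)x_i^{-1}$ is orthogonal to
$Zx_i^{-1}$, so $Y_{ij}\le Z^\perp$. Since $Zx_i\le S$, the sum
$S+P_{ij}+Y_{ij}$ is direct. We thus obtain a direct sum
$$M_0=P\oplus\bigoplus_{i,j}P_{ij}\oplus\bigoplus_{i,j}Y_{ij}
\le Z^\perp.$$

\emph{Step 2: an abstract model of $u$.} Let the integers $a_{ij}$ and
$b_{ij}$ be distinct powers of $3$, and let $p>3$ be a prime larger
than twice the largest of them. Then the differences of ordered pairs
of distinct numbers from the list $0,a_{ij},b_{ij}$ are nonzero and
pairwise distinct modulo $p$. Put
$$M=\bigoplus_{t\in\Z/p}\bigl(P^{(t)}\oplus Z^{(t)}\bigr),$$
where $P^{(t)}$ and $Z^{(t)}$ are copies of $P$ and $Z$, and let
$\theta$ be the shift $t\mapsto t+1$. Regard $M_0$ as a subspace of
$M$ by identifying $P^{(0)}$ with $P$, $P^{(a_{ij})}$ with $P_{ij}$
through $\varphi_{ij}$, and $Z^{(b_{ij})}$ with $Y_{ij}$ through
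$\psi_{ij}$.

The form on $M_0$ extends to a $\theta$-invariant form on $M$. On each
summand take the form of $P$ or $Z$; this is consistent because
$\varphi_{ij}$ and $\psi_{ij}$ are isometries. By the choice of the
exponents, an ordered pair of distinct summands has at most one
$\theta$-translate consisting of two summands of $M_0$. If there is
one, transport the pairing from it. Otherwise let the pairing be zero.

Let $\widehat M=M\oplus M^*$, where the dual space $M^*$ (the
conjugate dual, in the unitary case) carries the zero form and is
paired naturally with $M$. This space is nondegenerate and $\theta$
acts on it. It is the direct sum of subspaces $\widehat M_t$,
$t\in\Z/p$, where $\widehat M_t$ consists of $P^{(t)}\oplus Z^{(t)}$
and its dual. These subspaces are permuted cyclically by $\theta$, and
$M_0\le\bigoplus_{t\ne-1}\widehat M_t$.

\emph{Step 3: realizing the model.} Use Lemma \ref{lem:gen} to extend
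the inclusion of $M_0$ in $Z^\perp$ to
$\bigoplus_{t\ne-1}\widehat M_t$, and call the image $T'$. Use it
again, with $S=Z+T'+\sum_iT'x_i$, to extend the embedding to
$\widehat M_{-1}$. Let $T=T'\oplus T''\le Z^\perp$ be the image of
$\widehat M$, where $T''$ is the image of $\widehat M_{-1}$. Let $u$
act as $\theta$ on $T$ and trivially on $T^\perp$. It permutes a basis
of $T$ in cycles of odd length $p$, so $u\in G(T)$.

Since $S+T''+T''x_i$ is direct, a vector $v\in T$ with $vx_i\in T$ has
no component in $T''$. So $T\cap Tx_i^{-1}\le T'$, which gives (ii).

For (i), put $g_{ij}=x_i^{-1}u^{a_{ij}}x_iu^{-b_{ij}}$. The element
$u$ fixes $Z$ pointwise, and $u^{a_{ij}}$ acts on $P$ as
$\varphi_{ij}$. Hence for $v\in Z$ we have
$$vf_jg_{ij}=\psi_{ij}(v)u^{-b_{ij}}=v^{(0)},$$
where $v^{(0)}$ is the copy of $v$ in $Z^{(0)}$. The right side does
not depend on $j$. Therefore $g_{i0}g_{ij}^{-1}$ agrees with $f_j$
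on $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:cl}]
Let $\eta>0$ be small in terms of $\delta$ and $k$, and choose an even
integer $b$ with $\eta m\le b\le2\eta m$. A \emph{block} will mean a
hyperbolic subspace of dimension $b$. By Lemma \ref{lem:gen} there is
an orthogonal sum $Z$ of twenty blocks with $Z\cap Zx_i=0$ for all
$i$. Call six of these blocks $A_1,A_2,A_3,C_0,C_1,C_2$.

Let $z\in G(Z)$ have order $3$, permute $A_1,A_2,A_3$ cyclically, and
act trivially on their orthogonal complement. The conjugates of $z$ by
elements of $G(A_1)$ are distinct. They remain distinct modulo
scalars, since they all fix $C_0$ pointwise. Also
$|G(A_1)|\ge|G(Z)|^\gamma$ for an absolute constant $\gamma>0$. By
Lemma \ref{lem:conj}, the group $G(Z)$ is controlled by conjugates
$z^{f_1},\dots,z^{f_l}$, with $f_j\in G(Z)$ and $l$ an absolute
constant. Take $p$, $T$ and $u$ from Lemma \ref{lem:route}.

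Now write
$$V=Z\perp T\perp R\perp C_3\perp\dots\perp C_{r-1},$$
where the $C_t$ are blocks, $r$ is prime to $6p$, and $\dim R\le6b$.
This is possible because one of any six consecutive integers is prime
to $6p$. By Lemma \ref{lem:gen} and Witt's theorem we may choose $R$
so that the sums $S+R+Rx_i$ are direct, where $S=Z+T+\sum_iTx_i$. Then
\begin{equation}\label{eq:R}
(T\perp R)\cap(T\perp R)x_i^{-1}=T\cap Tx_i^{-1}.
\end{equation}
Since $\eta$ is small, we also have $\dim(T\perp R)\le m/10$.

Let $\sigma\in G$ have order $r$, permute $C_0,\dots,C_{r-1}$
cyclically, and act trivially on their orthogonal complement. Put
$$y=zu\sigma.$$
The three factors act on mutually orthogonal subspaces. Their orders
are pairwise coprime and bounded, since $r\le1/\eta$. So each factor
is a bounded power of $y$.

Fix $i$, and consider control by $\{x_i,y\}$. A word that agrees with
$f_j$ on $Z$ preserves $Z^\perp$, so it conjugates $z$ to $z^{f_j}$.
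By Lemma \ref{lem:route}(i), the group $G(Z)$ is therefore controlled.

Put $W_2=Z$ and $W_{t+1}=W_t\perp C_{t+1}$. We claim that every
$G(W_t)$ is controlled. The group $G(Z)$ contains an element of order
$3$ that permutes $C_0,C_1,C_2$ and is trivial on their orthogonal
complement. Its conjugate $\rho$ by $\sigma^{t-1}$ is controlled, lies
in $G(W_{t+1})$, and permutes $C_{t-1},C_t,C_{t+1}$. The pointwise
stabilizers of $C_{t+1}$ and $C_{t+1}\rho$ in $G(W_{t+1})$ are
$G(W_t)$ and $G(W_t)^\rho$. So Lemma \ref{lem:fix}, applied in the
space $W_{t+1}$, proves the claim by induction on $t$.

In particular $G(W_{r-1})=G_{T\perp R}$ is controlled. Conjugate it by
$x_i^{-1}$ and apply Lemma \ref{lem:fix}. By \eqref{eq:R}, the
pointwise stabilizer of $T\cap Tx_i^{-1}$ is controlled, and hence so
are its conjugates by the powers of $u$. By Lemma \ref{lem:route}(ii)
and $p-1$ more applications of Lemma \ref{lem:fix}, the group $G$ is
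controlled.
\end{proof}

\section{Groups of bounded rank}\label{sec:bdd}

In this section all constants depend only on the rank, and groups act
on the left. Here almost every partner works.

\begin{prop}\label{pr:bdd}
Let $G$ be a finite simple group of Lie type of bounded rank, and let
$1\ne x\in G$. Then $\{x,y\}$ is $\eps$-expanding for all but
$O(|G|^{1-c})$ elements $y\in G$, where $\eps,c>0$ depend only on the
rank.
\end{prop}

Let $X$ be the corresponding adjoint algebraic group over
$F=\overline{\F}_p$. Embed it in a special linear group by a fixed
embedding defined over $\Z$. Up to conjugacy, a Steinberg endomorphism
of $X$ has the form $\mathrm{Fr}_q\circ\rho$. Here $\mathrm{Fr}_q$
raises matrix entries to the power $q$, and $\rho$ is one of boundedly
many graph automorphisms or exceptional isogenies, which are defined
over $\F_p$ and have bounded degree. The fixed point group and its
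derived group have order comparable to $q^{\dim X}$. Our $G$ is such a
derived group, and we may assume that $q$ is large.

Let $R_d$ be the space of functions on $X$ given by polynomials of
degree at most $d$ in the matrix entries. It is an $X$-module under
right translation. For a field $K\supseteq F$, call a subset of $X(K)$
\emph{$d$-dense} if no nonzero element of $R_d\otimes K$ vanishes on
it. We use the following results.
\begin{enumerate}
\item[(A)] There is a constant $\gamma>0$ such that every proper
subgroup of $G$ has index at least $|G|^\gamma$ \cite{LaS}.
\item[(B)] There is a constant $d_0$ such that every finite
$d_0$-dense subgroup of $X$ lies between the fixed point group of a
Steinberg endomorphism and its derived group. This is
\cite[Theorem 0.5]{LP}, with $d_0$ bounding the degrees of the matrix
coefficients of the representation in that theorem.
\item[(C)] Let $\mu$ be the uniform measure on a symmetric generating
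set $S$ of $G$ of bounded size. Suppose that
$\mu^{*\ell}(H)<|G|^{-c}$ for some even $\ell=O(\log|G|)$ and all
proper subgroups $H$. Then $S$ is $\eps$-expanding, where $\eps>0$
depends only on the constants. This is the Bourgain--Gamburd criterion
\cite[Proposition 3.1]{BGGT}, whose other hypotheses hold by
\cite{LaS,BGT,PS}.
\end{enumerate}

\begin{lemma}\label{lem:dense}
{\rm(i)} A nonzero $f\in R_d$ vanishes on a proportion $O(d/q)$ of
$G$.

{\rm(ii)} If $g_1,\dots,g_j\in X(K)$ generate a $d$-dense subgroup,
then the words of length at most $\dim R_d$ in them form a $d$-dense
set. Thus generating a $d$-dense subgroup is an open condition, given
by the nonvanishing of one of finitely many determinants.
\end{lemma}

\begin{proof}
(i) The zero set of $f$ has dimension at most $\dim X-1$ and degree
$O(d)$. The fixed points of $\mathrm{Fr}_q\circ\rho$ on it are cut out
by equations of degree $O(q)$. By the B\'ezout inequality
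\cite[Proposition 2.3]{HS} there are $O(dq^{\dim X-1})$ of them.

(ii) We use the escape argument of \cite{EMO}. The spaces of functions
in $R_d\otimes K$ vanishing on all words of length at most $i$
decrease with $i$. Once two consecutive ones agree, they are invariant
under the generators. They then vanish on the whole subgroup, and so
are zero.
\end{proof}

Put $K=F(t)$. The next proof is a ping-pong argument with bounded
multiplicities, in the spirit of \cite{Br}.

\begin{lemma}\label{lem:pp}
There are $y(t)\in X(F[t^{\pm1}])$, with entries of bounded degree,
and boundedly many words $a_1,\dots,a_n$ of bounded length in $x$ and
$y(t)$, where $n\ge16$, with the following properties.
\begin{enumerate}
\item[(i)] The $a_i$ freely generate a free group.
\item[(ii)] Let $L$ be a line in $\bigwedge^jR_{d_0}\otimes K$ that is
not $X$-invariant. A random word of length $\ell$ in the $a_i^{\pm1}$
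fixes $L$ with probability at most $2^{-\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d_1=d_0\dim R_{d_0}$, $D=\dim R_{d_1}$ and $n=16D$, and let $d_2$
be a large constant. By \cite{GK} there is $y_0$ with
$\langle x,y_0\rangle=G$. By Lemma \ref{lem:dense}(i), the group $G$
is $d_2$-dense. Semisimple elements are dense in $X$, so by Lemma
\ref{lem:dense}(ii) there is a semisimple $s\in X$ such that
$\langle x,s\rangle$ is $d_2$-dense. Choose a maximal torus containing
$s$, and let $\lambda$ be the sum of its positive coroots. Put
$y(t)=s\lambda(t)$. Since $y(1)=s$, the group $\langle x,y(t)\rangle$
is $d_2$-dense as well.

Let $v_+,v_-$ be the highest and lowest root vectors in the Lie
algebra, with coordinate functionals $v_+^*,v_-^*$. We choose words
$h_1,\dots,h_n$ in $x$ and $y(t)$, one after another, such that
\begin{enumerate}
\item any $D$ of them form a $d_1$-dense set;
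\item $v_\alpha^*(h_ih_j^{-1}v_{\alpha'})\ne0$ for $i\ne j$ and all
signs $\alpha,\alpha'$.
\end{enumerate}
At each step we must avoid boundedly many hypersurfaces of bounded
degree. If $d_2$ is large enough, Lemma \ref{lem:dense}(ii) lets us do
this with words of bounded length.

Give $K$ the ultrametric absolute value that is trivial on $F$ and has
$|t|=2$. Use supremum norms with respect to bases over $F$. Nonzero
Laurent polynomials of bounded degree have absolute values bounded
above and below. So there is a constant $C\ge2$ with three properties.
The $h_i^{\pm1}$ have norm at most $C$ on all the modules below. The
entries in (2) have absolute value at least $1/C$. Finally, by (1) and
Cramer's rule, every $f\in R_{d_1}\otimes K$ satisfies
\begin{equation}\label{eq:gp}
|f(h_i)|\ge\|f\|/C\quad\text{for all but fewer than $D$ indices $i$.}
\end{equation}
Fix $N$ with $2^N>C^7$, and put $a_i=h_i^{-1}y(t)^Nh_i$.

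(i) On the Lie algebra, the letter $a_i^{\pm1}$ is a scalar of
absolute value at least $2^N$ times $P\otimes\phi+E$, where
$P=h_i^{-1}v_\pm$, $\phi=v_\pm^*h_i$ and $\|E\|\le C^22^{-N}$. Let
$P'$ be the vector belonging to any letter other than the inverse of
this one. Then $|\phi(P')|\ge1/C$. It follows that our letter maps a
vector $P'+\xi'$ with $\|\xi'\|\le C^{-3}$ to a vector $c(P+\xi)$ with
$\|\xi\|\le C^{-3}$ and $|c|>C^6$. So a nonempty reduced word
increases the norm of the vector belonging to its rightmost letter,
and is not the identity.

(ii) Let $M(e)$ be the largest submodule of $\bigwedge^jR_{d_0}$ all
of whose $\lambda$-weights are at most $e$. Take $e$ minimal with
$L\le M(e)\otimes K$. The weights of any $X$-module sum to zero. So if
$e\le0$, then $\lambda$, and hence $X$, acts trivially on $M(e)$,
contrary to the hypothesis on $L$. Thus $e>0$, and we may replace $L$
by its image in $M\otimes K$, where $M=M(e)/M(e-1)$.

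Let $\pi$ be the projection of $M$ onto the weight space of weight
$e$. The kernel of $\pi$ contains no nonzero submodule, by the
definition of $M(e-1)$. The image of $\pi$ contains none, because
$e>0$. Hence the $F$-linear maps sending $v$ to the functions
$g\mapsto\pi gv$ and $g\mapsto(1-\pi)gv$ are injective, and so they
preserve norms over $K$. The coordinates of these functions lie in
$R_{d_1}\otimes K$. Define sets of lines in $M\otimes K$ by
\begin{align*}
\mathcal A_i&=\{Kv:\|(1-\pi)h_iv\|<\|v\|/C\},\\
\mathcal B_i&=\{Kv:\|\pi h_iv\|<\|v\|/C\}.
\end{align*}
By \eqref{eq:gp}, each line lies in fewer than $D$ of the
$\mathcal A_i$ and in fewer than $D$ of the $\mathcal B_i$. If
$Kv\notin\mathcal B_i$, then
$$\|a_iv\|\ge2^{Ne}\|v\|/C^2,\qquad
\|(1-\pi)h_ia_iv\|\le2^{N(e-1)}C\|v\|,$$
so $Ka_iv\in\mathcal A_i$. For square-summable functions $\xi,\zeta$
of norm one on the set of lines, the Cauchy--Schwarz inequality gives
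$$\Bigl|\sum_i\langle a_i\xi,\zeta\rangle\Bigr|
\le\sum_i\bigl(\|1_{\mathcal B_i}\xi\|+\|1_{\mathcal A_i}\zeta\|\bigr)
\le2\sqrt{nD}=n/2.$$
So the averaging operator of the $a_i^{\pm1}$ has norm at most $1/2$,
which proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:bdd}]
Put $\ell=2\lceil\log_2q\rceil$ and $D_0=\dim R_{d_0}$. Let
$w_1,\dots,w_{D_0}$ be independent random words of length $\ell$ in
the $a_i^{\pm1}$. We regard them as functions of $y$, of degree
$O(\ell)$.

We claim that, with probability $1-O(2^{-\ell})$, the elements
$w_j(y(t))$ generate a $d_0$-dense group and $w_1(y(t))$ has infinite
order. The second assertion follows from Lemma \ref{lem:pp}(i) and
Kesten's bound for the return probability in a free group. For the
first, let $I_j\le R_{d_0}\otimes K$ consist of the functions
vanishing on the group generated by the first $j$ of these elements.
If $I_j\ne0$, then $I_j$ is not $X$-invariant, since its members
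vanish at $1$. Apply Lemma \ref{lem:pp}(ii) to the top exterior power
of $I_j$. Except with probability $2^{-\ell}$, the next element does
not preserve $I_j$, and then $I_{j+1}\ne I_j$. After $D_0$ such steps
we reach $0$. This proves the claim.

Fix words as in the claim. By Lemma \ref{lem:dense}, the group
$H_y=\langle w_1(y),\dots,w_{D_0}(y)\rangle$ is $d_0$-dense for all
$y\in G$ outside a proportion $O(\ell/q)$. Suppose that $H_y$ is
$d_0$-dense and proper in $G$. By (B) and (A), it is fixed pointwise
by a conjugate of some $\mathrm{Fr}_{q'}\circ\rho'$ with
$q'=O(q^{1-\gamma})$. Passing to a power of this endomorphism, we may
assume that $q^{1/3}\le q'\le q^{1-c_1}$ for a constant $c_1>0$. There
are $O(\log q)$ possibilities for $(q',\rho')$.

We are in characteristic $p$ and $w_1(y(t))$ has infinite order. So
some coefficient $\chi$ of the characteristic polynomial takes a
nonconstant value at $w_1(y(t))$. Since $\chi$ is a class function
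defined over $\F_p$, our element $y$ satisfies
\begin{equation}\label{eq:sub}
\chi(w_1(y))=\chi(\rho'w_1(y))^{q'}.
\end{equation}
This is not an identity on $X$. Indeed, at $y(t)$ the left side is a
nonconstant Laurent polynomial with exponents $O(\ell)$, so it is not
a $q'$-th power. By Lemma \ref{lem:dense}(i), equation \eqref{eq:sub}
holds for a proportion $O(\ell q^{-c_1})$ of the elements $y\in G$.

Let $P(y)$ be the probability, over the random words, that
$H_y\ne G$. We have shown that the average of $P(y)$ over $G$ is
$O(\ell^2q^{-c_1})$. So $P(y)\le q^{-c_1/3}$ for all $y$ outside a
proportion $O(q^{-c_1/3})$. By Lemmas \ref{lem:pp}(i) and
\ref{lem:dense}(i), we may also assume that the $2n$ elements
$a_i(y)^{\pm1}$ are distinct. For such $y$ these elements generate
$G$, and the uniform measure $\mu$ on them satisfies
$\mu^{*\ell}(H)^{D_0}\le P(y)$ for every proper subgroup $H$. By (C)
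they form an expanding set. They are words of bounded length in $x$
and $y$, so $\{x,y\}$ is expanding too.
\end{proof}

\section{Large and small classes}\label{sec:end}

It remains to compare class sizes with supports.

\begin{proof}[Proof of Theorems \ref{th:many} and \ref{th:main}(i)]
A permutation of degree $n$ moving $s$ points has at most $n^s$
conjugates. An element of support $s$ in a classical group of
dimension $n$ has at most $|F|^{2ns}$ conjugates, where $F$ is as in
Section \ref{sec:cl}. In both cases, for large $n$, the condition
$|x_i^G|\ge|G|^\delta$ gives $s\ge\delta n/10$. So Propositions
\ref{pr:alt} and \ref{pr:cl} apply once $n$ is large in terms of
$\delta$ and $k$.

All but finitely many of the remaining groups are of Lie type and of
bounded rank. If such a group is large, the $k$ exceptional sets of
Proposition \ref{pr:bdd} do not cover it. This proves Theorem
\ref{th:many} for large $G$. For $k\le2$, in each of the finitely many
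remaining groups the elements $x_i$ have a common generating partner,
by \cite[Theorem 1.2]{BGK}. We then only need to decrease $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Since $\langle x,y\rangle=G$, we have $x\ne1$. By (A) we may assume
that $G$ is alternating of large degree $n$ or classical of large
dimension $n$. Let $s$ be the number of points moved by $x$ in the
first case, and the support of a lift of $x$ in the second. We first
show that $s/n$ is bounded below, and may assume that $s\le n/2$.

Put $l=\lfloor n/(2s)\rfloor$. We claim that some transitive $G$-set
of size at least $n$ contains $l$ distinct points
$\omega,\omega y,\dots,\omega y^{l-1}$, all fixed by $x$. In the
alternating case every cycle of $y$ contains a point moved by $x$. So
the $n-s$ fixed points of $x$ split into at most $s$ runs along the
cycles of $y$, and one run has length at least $l$. In the classical
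case $x$ has an eigenspace $U$ of codimension $s$. As $ls<n$, there is
$v\ne0$ with $vy^j\in U$ for $0\le j<l$. The lines spanned by these
vectors are distinct, for otherwise they would span a proper subspace
invariant under $x$ and $y$. Their $G$-orbit has at least $n$ points,
by irreducibility. This proves the claim.

The characteristic function of these $l$ points is fixed by $x$, and
$y$ moves it a distance at most $\sqrt2$. Its component orthogonal to
the constants has squared norm at least $l/2$. Hence $\eps^2\le4/l$,
and $s/n$ is bounded below in terms of $\eps$.

It follows that there is a subset $Z$ disjoint from $Zx$, or by Lemma
\ref{lem:gen} a hyperbolic subspace $Z$ with $Z\cap Zx=0$, whose size
or dimension is between $cn$ and $n/10$. Here $c>0$ depends only on
$\eps$. Let $H$ be $\Alt(Z)$ or $G(Z)$ respectively, and let
$1\ne g\in H$. Then $g\ne g^x$, because the two elements are supported
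on $Z$ and on $Zx$. In the classical case they do not differ by a
scalar either, since both fix $(Z+Zx)^\perp$ pointwise. Therefore
$|x^G|\ge|H|\ge|G|^\delta$, with $\delta>0$ depending only on $\eps$.
\end{proof}

\section{Concluding remarks}

The partners constructed in Sections \ref{sec:alt} and \ref{sec:cl}
have order bounded in terms of $\delta$ and $k$. Since expanders have
logarithmic diameter, Theorem \ref{th:main} also shows that every
element with $|x^G|\ge|G|^\delta$ lies in a generating pair whose
Cayley graph has diameter $O_\delta(\log|G|)$.

Our lower bound for $\eps$ is far from the upper bound of Section
\ref{sec:end}, because we glue the blocks together one at a time. It
also deteriorates as $k$ grows, which does not happen in bounded rank.
We leave two questions open.

\begin{quest}
Can $\eps$ in Theorem \ref{th:main}(i) be taken to be a fixed power of
$\delta$, up to a constant factor?
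\end{quest}

\begin{quest}
Can $\eps$ in Theorem \ref{th:many} be taken to be independent of $k$,
with only $N$ depending on $k$?
\end{quest}

\end{document}
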